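# The Calabi–Yau equation on tamed almost complex four-manifolds: existence and partial regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $J$ be an almost complex structure tamed by a symplectic form on a closed four-manifold with $b^+=1$. We prove that the Calabi–Yau equation has a unique weak solution for every volume form. The solution is a smooth almost Kähler form outside a closed set of dimension less than four. For arbitrary $b^+$ we prove unconditional a priori estimates: higher integrability, a Hölder bound for a potential, Sobolev and diameter bounds, and $C^\infty$ bounds off a set of arbitrarily small volume. We also prove Donaldson's full conjecture near every Kähler structure, in a neighbourhood independent of the volume form.

## 1. Introduction

Let $M$ be a closed connected four-manifold, $J$ a smooth almost complex structure, $\Omega$ a symplectic form taming $J$, and $\sigma$ a smooth positive volume form. The Calabi–Yau equation is
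$$d\omega=0,\qquad \omega\text{ is compatible with }J,\qquad [\omega]=[\Omega],\qquad \omega^2=\sigma. \tag{CY}$$
In the Kähler case Yau [Ya] solved it whenever $\int\sigma=\int\Omega^2$. Donaldson [Do] conjectured that smooth solutions always satisfy $C^\infty$ bounds depending only on $(J,\Omega,\sigma)$. When $b^+=1$ this would give existence for every $J$ and $\sigma$.

**Previous results.** Weinkove [We] reduced the bounds, for compatible $\Omega$, to a $C^0$ bound on a potential. He solved the equation when the Nijenhuis tensor is smaller than a constant depending on $\sigma$. Tosatti, Weinkove and Yau [TWY] reduced the conjecture to an exponential integral bound on the potential. They proved it under a curvature condition which holds near the Fubini–Study structure. The required bound was later weakened [TW2, GP], but it has not been proved; see [To]. The equation has also been solved on certain torus bundles for volume forms with symmetry [TW1, FLSV, BFV].

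Recently [OA] proved that every tamed $J$ has a compatible symplectic form. That theorem does not prescribe the volume form or address the estimates. To my knowledge, no general existence theorem for (CY) was known, even for weak solutions.

**New results.** A *weak solution* is a form with $L^1$ coefficients which is closed as a current, lies in $[\Omega]$, and satisfies the pointwise conditions in (CY) almost everywhere.

**Theorem A.** *Suppose $b^+(M)=1$ and $\int\sigma=\int\Omega^2$. Then (CY) has exactly one weak solution. It is a smooth almost Kähler form outside a closed set of upper Minkowski dimension less than four.*

*The same holds for any $b^+$ if the closed $J$-anti-invariant forms orthogonal to $[\Omega]$ form a space of dimension $b^+-1$.*

The next theorem has no hypothesis on $b^+$, and it applies in particular to every smooth solution. We write $T_{ac}$ for the absolutely continuous part of a current $T$.

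**Theorem B.** *Suppose $\int\sigma\ge\int\Omega^2$. Let $T$ be a closed positive $(1,1)$-current in $[\Omega]$ with $T_{ac}^2\ge\sigma$. Then $\int\sigma=\int\Omega^2$, and $T$ is a weak solution $\omega$. There are constants $\delta,C>0$, depending only on $(J,\Omega,\sigma)$, such that:*

1. *$\|\omega\|_{L^{1+\delta}}\le C$, and $\int_{B(x,r)}|\omega|\le Cr^{2+\delta}$ for all $x,r$.*
2. *$\Omega-\omega=d(d^c\varphi+a)$ for a function $\varphi$ and a one-form $a$ with $\|\varphi\|_{C^\delta}+\|a\|_{C^\delta}\le C$.*
3. *For $0<r<1$, outside a closed set of volume at most $Cr^\delta$, the form $\omega$ is smooth and $|\nabla^k\omega|\le C_{k,r}$ for all $k$. Its singular set has upper Minkowski dimension at most $4-\delta$.*
4. *If $\omega$ is smooth, its metric $g_\omega$ satisfies $\|\chi\|_{L^{8/3}}\le C\|\chi\|_{W^{1,2}(g_\omega)}$ for all functions $\chi$, and $\operatorname{diam}(M,g_\omega)\le C$.*

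**Theorem C.**

*(a) Every Kähler structure $(J_0,\omega_0)$ on $M$ has a $C^\infty$ neighbourhood $\mathcal U$ such that Donaldson's conjecture holds for all $(J,\Omega)\in\mathcal U$ and all $\sigma$. If $\int\sigma=\int\Omega^2$, there is a smooth $J$-compatible symplectic form with square $\sigma$ and class in $\mathbb R[\Omega]\oplus\operatorname{Re}H^{2,0}(M,J_0)$. The class is $[\Omega]$ if $b^+=1$.*

*(b) Let $\omega_i$ be smooth solutions for data converging smoothly to any $(J,\Omega,\sigma)$. Let $\Sigma$ be a finite disjoint union of points and embedded closed $J$-holomorphic curves. If the $\omega_i$ are uniformly bounded on compact subsets of $M\setminus\Sigma$, they are bounded in $C^\infty(M)$.*

I do not prove that the singular set is always empty, so Donaldson's conjecture in full generality remains open.

**Method.** We construct a regularization of closed positive currents that has three properties despite non-integrability:

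- It changes a current by $d(d^cv+b)$ with $b$ *bounded*. A direct estimate of $b$ diverges logarithmically, and a cancellation coming from closedness removes the divergence.
- It almost preserves positivity and lower volume bounds.
- Both properties survive when the smoothing radius varies from point to point.

We then compare a solution with its regularizations by integration by parts.

Smoothing along the Chern connection is due to Demailly [De]; almost complex versions appear in [Pa, TWZZ]. The variable radius is a potential-free form of Kiselman's minimum principle [Ki], used for Monge–Ampère equations in [BD, DD]. The fact that smoothing loses positivity only to second order is also used in [OA].

## 2. Conventions

Put $F=\Omega^{1,1}$, $g=F(\cdot,J\cdot)$, $dV=F^2$ and $\sigma=f^2dV$ with $f>0$. On one-forms $J\alpha=-\alpha\circ J$, and $d^c=Jd$.

We write $A\lesssim B$ for $A\le CB$. Constants depend only on the data, and are uniform when the data vary in a $C^\infty$-compact set. The small exponent $\delta>0$ may decrease from line to line.

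A positive current $T$ is a $J$-invariant two-form with measure coefficients such that $T(X,JX)\ge0$. Its trace measure $\mu=T\wedge F=T\wedge\Omega$ is comparable to $|T|$. The pairing $\alpha\wedge J\beta\wedge T$ on one-forms is symmetric and nonnegative.

On positive forms, $P\mapsto(P^2/dV)^{1/2}$ is concave and
$$P\wedge Q\ge\sqrt{P^2Q^2}. \tag{2.1}$$
For definite forms, equality holds only if they are proportional. Thus $T_{ac}^2\ge\sigma$ if and only if $T\wedge Q\ge\sigma$ for all continuous positive $Q$ with $Q^2=\sigma$. In particular, this condition is convex and weakly closed.

## 3. Regularization

In this section $T$ is a closed positive current in $[\Omega]$, so $\mu(M)=\int\Omega^2$. Before Proposition 3.4, no constant depends on $\sigma$.

### The construction

Let $\nabla$ be the canonical connection: $\nabla g=\nabla J=0$, and the torsion has no $(1,1)$ part. Write $\operatorname{Tor}=\operatorname{Tor}'+N$, where $\operatorname{Tor}'$ is complex bilinear and $N$ is antilinear in each variable. Then $N$ is a constant multiple of the Nijenhuis tensor.

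Let $\exp$ be the exponential map of $\nabla$. Fix $\iota>0$ such that each $\exp_x$ embeds the ball of radius $2\iota$, and put
$$E_x(\xi)=\exp_x\!\big(\xi/\sqrt{1+|\xi|^2/\iota^2}\big),\qquad \xi\in T_xM.$$
Identify the tangent spaces at $x$ and $y=E_x(\xi)$ by radial parallel transport. The Jacobi equation shows that $dE$ sends the horizontal lift of $X$ and the vertical lift of $W$ to
$$\tilde X=X+\operatorname{Tor}(\xi,X)+O(|\xi|^2|X|),\qquad W+\tfrac12\operatorname{Tor}(\xi,W)+O(|\xi|^2|W|). \tag{3.1}$$
Both linear maps are bounded uniformly in $\xi$. Since $\operatorname{Tor}(\xi,J\xi)=0$, the images of the vertical vectors $\xi$ and $J\xi$ are
$$R=\xi+O(|\xi|^3),\qquad \Theta=J\xi+O(|\xi|^3). \tag{3.2}$$

By Narasimhan–Ramanan [NR], $TM$ embeds as a Hermitian subbundle of some $M\times\mathbb C^l$ so that $\nabla=\pi\circ d$, where $\pi$ is orthogonal projection. Their construction is explicit and can be made to depend continuously on nearby data.

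Fix $K=100$. Let $z\in\mathbb C^l$ be random, with density proportional to $(1+|z|^2)^{2-l-K}$. Write $\zeta=\tau+i\theta$ and $r=e^\tau$. The vector $\xi=e^\zeta\pi_xz$ has density
$$\rho_r(\xi)=c_Kr^{-4}(1+|\xi|^2/r^2)^{-K}.$$
Given $\xi$, the vector $\nabla_X\xi=e^\zeta\pi(\partial_X\pi)(1-\pi)z$ has mean zero and second moment $O((r^2+|\xi|^2)|X|^2)$.

Put $\Phi_z(x,\zeta)=E_x(e^\zeta\pi_xz)$. For a smooth closed form $T$, the expectation $\widehat T=\mathbb E\,\Phi_z^*T$ is a closed form on $M\times\mathbb C$, invariant in $\theta$. Write
$$\widehat T=T_\tau+d\tau\wedge p_\tau+d\theta\wedge q_\tau+m_\tau\,d\tau\wedge d\theta.$$
Let $\langle\,\cdot\,\rangle$ denote integration over $T_xM$ against $\rho_r\,d\xi$, with $T$ evaluated at $E_x(\xi)$. Terms linear in $\nabla\xi$ average to zero, so
$$\begin{gathered}T_\tau(X,Y)=\langle T(\tilde X,\tilde Y)\rangle+O\big(\langle(r^2+|\xi|^2)|T|\rangle|X||Y|\big),\\ p(X)=\langle T(R,\tilde X)\rangle,\qquad q(X)=\langle T(\Theta,\tilde X)\rangle,\qquad m=\langle T(R,\Theta)\rangle.\end{gathered} \tag{3.3}$$
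Put $T^x=E_x^*T$ and $\operatorname{tr}T^x=\sum_jT^x(e_j,Je_j)$, for a unitary basis $e_1,e_2$ of $T_xM$. Define
$$n_\tau=\frac{\langle(r^2+|\xi|^2)\operatorname{tr}T^x\rangle}{2K-2},\qquad \nu_\tau=n_\tau+r^4.$$

After the substitution $y=E_x(\xi)$, each of $T_\tau,p,q,m,n$ is obtained by integrating $T$ against a kernel on $M\times M$. These kernels are $C^4$, with norms $O(r^{-C})$, because $\rho_r$ decays rapidly. This defines all these objects for currents.

**Lemma 3.1.** *The form $T_\tau$ is closed and cohomologous to $T$, and*
$$\partial_\tau T_\tau=dp,\qquad \partial_\tau n=m,\qquad q=-dn.$$

*Proof.* The assertions are linear and pass to weak limits, so we may take $T$ to be any smooth closed form. The equation $d\widehat T=0$ gives $dT_\tau=0$, $\partial_\tau T_\tau=dp$ and $\partial_\tau q=-dm$.

For a decaying weight $k$ and affine vector fields $U,V,W$ on $T_xM$, integrating $k\,dT^x(U,V,W)=0$ gives
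$$\sum_{\rm cyclic}\int\big\{\operatorname{div}(kU)\,T^x(V,W)+k\,T^x([U,V],W)\big\}\,d\xi=0. \tag{3.4}$$
Take $k=(r^2+s^2)\rho_r/(2K-2)$, where $s=|\xi|$. Use the fields $(\xi,e_j,Je_j)$ and sum over $j$:
$$\int(sk'+2k)\operatorname{tr}T^x\,d\xi=\int\frac{k'}s\,T^x(\xi,J\xi)\,d\xi.$$
Since $sk'+2k=-\partial_\tau k$ and $k'/s=-\rho_r$, this says $\partial_\tau n=m$. Hence $q+dn$ is independent of $\tau$. As $\tau\to-\infty$ we have $q+dn\to0$ and $T_\tau\to T$, which proves the remaining assertions. ∎

**Lemma 3.2.** *There are $\tau_0<-1$ and $\Lambda\ge1$ such that, for $\tau\le\tau_0$,*
$$\nu_\tau(x)\asymp r^4+r^{-2}\int\big(1+d(x,y)^2/r^2\big)^{1-K}d\mu(y), \tag{3.5}$$
$$\langle(r^2+|\xi|^2)|\xi|^j|T|\rangle\lesssim r^{j/2}\nu_\tau\quad(0\le j\le4),\qquad \langle|T(R,\Theta)|\rangle\le m+Cr\nu_\tau. \tag{3.6}$$
*Moreover $\partial_\tau(e^{\Lambda r}\nu_\tau)>0$. In particular $\nu_t\lesssim\nu_\tau\lesssim1$ for $t\le\tau$, and $\mu(B(x,r))\lesssim r^2$.*

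*Proof.* The region $|\xi|>\sqrt r$ contributes $O(r^{10})$ to all these integrals. On the remaining region, $|\xi|\asymp d(x,y)$ and $\operatorname{tr}T^x\asymp|T|$. This proves (3.5) and the first part of (3.6).

By (3.2), $T(R,\Theta)=T(\xi,J\xi)+O(|\xi|^4|T|)$, and the first term is nonnegative. This proves the second part of (3.6). It follows that $\partial_\tau\nu\ge m\ge-Cr\nu$, so we may take any $\Lambda>\max(1,C)$. ∎

The next proposition replaces the $dd^c$-lemma.

**Proposition 3.3.** *For $t<\tau\le\tau_0$, the form $b_{t,\tau}=\int_t^\tau(p_s-d^c\nu_s)\,ds$ satisfies*
$$|b_{t,\tau}|\lesssim(\|N\|_\infty+\sqrt r)\,\nu_\tau$$
*pointwise, uniformly in $t$. Also*
$$T_\tau-T_t=d\Big(d^c\!\int_t^\tau\nu_s\,ds+b_{t,\tau}\Big). \tag{3.7}$$

*Proof.* Equation (3.7) follows from Lemma 3.1. Let $X$ be a unit vector. Since $d^c\nu(X)=q(JX)$, equations (3.1)–(3.3), (3.6) and the $J$-invariance of $T$ give
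$$(p-d^c\nu)(X)=2\langle T^x(\xi,N(\xi,X))\rangle+O(\sqrt r\,\nu).$$
The error integrates to $O(\sqrt r\,\nu_\tau)$.

Write $N(\xi,X)=JB\xi$, with $B$ antilinear. The vector field $B\xi$ is divergence free, and $[J\xi,B\xi]=-2JB\xi$. Apply (3.4) with weight $\rho_r$ and fields $(\xi,J\xi,B\xi)$. Since $\operatorname{div}(\rho_r\xi)=-\partial_\tau\rho_r$, we get
$$2\langle T^x(\xi,JB\xi)\rangle=\partial_\tau\langle T^x(J\xi,B\xi)\rangle-\int\frac{\rho_r'(|\xi|)}{|\xi|}\,g(\xi,B\xi)\,T^x(\xi,J\xi)\,d\xi.$$
The first term on the right is the derivative of a quantity of size $O(|B|\nu)$. Because $|s\rho_r'(s)|\le2K\rho_r(s)$, (3.6) bounds the second by $C|B|(\partial_\tau n+Cr\nu)$. Both therefore integrate over $[t,\tau]$ to $O(|B|\nu_\tau)$. ∎

**Proposition 3.4.** *Assume $T_{ac}^2\ge\sigma$. Let $\tau(x)$ be a sufficiently negative $C^2$ function. Suppose either that $\tau$ is constant, or that $e^{\Lambda r(x)}\nu_{\tau(x)}(x)$ is a constant $c$. Put*
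$$S=T_{\tau(x)}+d\tau\wedge p_{\tau(x)},\qquad \nu=\nu_{\tau(x)}(x).$$
*Then $S^{1,1}+C\nu F$ is positive, and its square is at least $(1-Cr^2)\sigma$. Consequently*
$$S\wedge T\ge\sigma-C_1\nu\mu. \tag{3.8}$$

*Proof.* The one-form $\ell=d\tau+i\,d^c\tau$ is complex linear. Lift tangent vectors to $M\times\mathbb C$ by $hX=(X,\ell(X))$. By Lemma 3.1,
$$h^*\widehat T=S+d\big[n_{\tau(x)}(x)\big]\wedge d^c\tau.$$
In the nonconstant case $n_{\tau(x)}(x)=ce^{-\Lambda r}-r^4$. So in both cases
$$S=h^*\widehat T+(\Lambda r\nu+4r^4)\,d\tau\wedge d^c\tau. \tag{3.9}$$

*Positivity.* Put $LX=\tilde X+d\tau(X)R+d^c\tau(X)\Theta$. Split $L=L'+L''$ into its complex linear and antilinear parts. By (3.1) and (3.2),
$$|L''X|\lesssim|\xi||X|+|\xi|^3|\ell(X)|.$$
Also $T(LX,LJX)=T(L'X,JL'X)-T(L''X,JL''X)$. With $P=\langle L'^*T\rangle\ge0$, equations (3.3) and (3.6) give
$$h^*\widehat T(X,JX)\ge P(X,JX)-C\nu|X|^2-Cr^2\nu|\ell(X)|^2.$$
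For small $r$, the last term of (3.9) absorbs the last term here. Thus $S^{1,1}+C\nu F\ge P$.

*Volume.* By concavity,
$$(P^2/dV)^{1/2}\ge\big\langle|{\det}_{\mathbb C}L'|\,f(y)\big\rangle.$$
The part of $L'$ involving $\ell$ has rank one, so the determinant is affine in $\ell$. Hence
$${\det}_{\mathbb C}L'\cdot f(y)/f(x)=1+Z+O\big(|\xi|^2(1+|\ell|)\big),\qquad Z=\ell(\xi)+\alpha(\xi),$$
where $\alpha$ is a bounded real-linear map to $\mathbb C$.

The law of $Z$ is symmetric, and $|1+Z|+|1-Z|\ge2\sqrt{1+(\operatorname{Im}Z)^2}$. So $\langle|1+Z|\rangle\ge1$ always. If $|\ell|$ exceeds a large constant, then
$$\langle|1+Z|\rangle\ge1+C^{-1}\min(r^2|\ell|^2,r|\ell|),$$
and for small $r$ this gain absorbs the error $O(r^2|\ell|)$. In either case $P^2\ge(1-Cr^2)\sigma$.

Finally, $\mu\ge f\,dV$, so $\sigma\lesssim\mu$ and $r^2\lesssim\nu$. Now (3.8) follows from (2.1). ∎

## 4. Higher integrability

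Assume the hypotheses of Theorem B. Put
$$\mathcal M(x)=1+\sup_{s>0}s^{-4}\mu(B(x,s)),\qquad I(\tau)=\int\nu_\tau\,d\mu.$$
By (3.5) and the weak maximal inequality,
$$r^2\lesssim\nu_\tau\lesssim\min(1,r^2\mathcal M),\qquad \int\nu_\tau\,dV\lesssim r^2,\qquad \int\mathcal M^{1/2}dV\lesssim1. \tag{4.1}$$

**Lemma 4.1.** *Let $0<c\le1\le A$, and let $S$ be a continuous two-form with*
$$S\wedge T\ge(1-Ac)\sigma+c\mu.$$
*Suppose that, for all sufficiently negative $t$,*
$$S-T_t=d(d^c\psi_t+a_t),\qquad \partial_t\psi_t=-\nu_t,\qquad |a_t|\le Ac,$$
*with $\psi_t\in C^2$ and $a_t\in C^1$. Put $\psi=\lim_{t\to-\infty}\psi_t$, which may take the value $+\infty$. Then for $0<\lambda\le(CA^2c)^{-1}$,*
$$\int e^{\lambda\psi}d\mu\le2A\int e^{\lambda\psi}\sigma.$$

*Proof.* Let $h(s)=e^{\lambda s}/(1+\epsilon e^{\lambda s})$. Then $0<h'\le\lambda h$ and $h(+\infty)=\epsilon^{-1}$. Evaluate $h$ at $\psi_t$. Integrating by parts and completing the square gives
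$$\int h\,(S-T_t)\wedge T=-\int h'\,d\psi_t\wedge(d^c\psi_t+a_t)\wedge T\le\frac14\int h'\,a_t\wedge Ja_t\wedge T\le\frac c2\int h\,d\mu.$$
Therefore
$$\frac c2\int h\,d\mu\le Ac\int h\,\sigma+\int h\,(T_t\wedge T-\sigma).$$
The measure $T_t\wedge T-\sigma$ has total mass $\int\Omega^2-\int\sigma\le0$. By (3.8), it is at least $-C_1\nu_t\mu$. So the last integral is at most
$$C_1\int\big(\epsilon^{-1}-h(\psi_t)\big)\nu_t\,d\mu.$$
This integrand is bounded and tends to zero at every point. Indeed, $\nu_t(x)$ has a limit by Lemma 3.2, and if that limit is positive then $\psi_t(x)\to+\infty$. Let $t\to-\infty$ and then $\epsilon\to0$. ∎

### Step 1: finite energy

Hodge theory gives $\Omega-T_{\tau_0}=da_0$ with $\|a_0\|_{C^1}\lesssim1$. By Proposition 3.3,
$$\Omega-T_t=d(d^c\varphi_t+a_0+b_{t,\tau_0}),\qquad \varphi_t=\int_t^{\tau_0}\nu_s\,ds, \tag{4.2}$$
and $a_0+b_{t,\tau_0}$ is uniformly bounded. By (4.1), $\varphi=\lim\varphi_t$ satisfies $0\le\varphi\lesssim1+\log\mathcal M$.

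Lemma 4.1, with $S=\Omega$, $c=1$ and $\lambda$ small, gives $\int e^{\lambda\varphi}d\mu\lesssim1$. In particular $\int_{-\infty}^{\tau_0}I(\tau)\,d\tau<\infty$. Since $e^{\Lambda r}I(\tau)$ is increasing,
$$|\tau|I(\tau)\to0\qquad(\tau\to-\infty). \tag{4.3}$$
Integrating (3.8) now shows that $\int\sigma=\int\Omega^2$. It also bounds the total variation:
$$\|T_\tau\wedge T-\sigma\|\lesssim I(\tau). \tag{4.4}$$

### Step 2: no concentration

We claim that
$$\sup_x\big(r^{-2}\mu(B(x,r))\big)^4\lesssim|\tau|I(\tau). \tag{4.5}$$
Let $v=\int_{\tau-1}^\tau\nu_s\,ds$ and $b=b_{\tau-1,\tau}$. Then $v\asymp\nu_\tau$ and $|b|\lesssim\nu_\tau$. By (3.7),
$$\int dv\wedge d^cv\wedge T=-\int v\,(T_\tau-T_{\tau-1})\wedge T-\int dv\wedge b\wedge T.$$
By (4.4) and Cauchy–Schwarz, this energy is $O(I(\tau))$. So is $\int v^2d\mu$.

In the coordinates $w=\exp_x^{-1}$, let $G$ be $\log(|w|^2+r^2)$ multiplied by a fixed cutoff. Since $J=J(x)+O(|w|)$,
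$$|dG|\lesssim\frac1{|w|+r},\qquad dd^cG\wedge T\ge\Big(\frac{\mathbf 1_{B(x,r)}}{Cr^2}-\frac C{|w|+r}\Big)\mu.$$
Quadratic mass growth gives $\int(|w|+r)^{-2}d\mu\lesssim|\tau|$. Multiply the second inequality by $v$, integrate by parts, and apply Cauchy–Schwarz:
$$r^{-2}\int_{B(x,r)}v\,d\mu\lesssim\sqrt{|\tau|I(\tau)}.$$
On $B(x,r)$ we have $v\gtrsim r^{-2}\mu(B(x,r))$, so (4.5) follows. By (4.3) and (3.5), $\nu_\tau\to0$ uniformly.

### Step 3: a variable radius

Let $c>0$ be small. Put $r_1=e^{\tau_1}=C\sqrt c$, with $C$ chosen so that $\nu_{\tau_1}>c$. By Step 2 and Lemma 3.2, there is a unique function $\tau_c<\tau_1$ such that
$$e^{\Lambda r_c(x)}\nu_{\tau_c(x)}(x)=c,\qquad r_c=e^{\tau_c}.$$
It is $C^4$ by the implicit function theorem. Let $S_c$ be the corresponding form in Proposition 3.4. For $t<\min\tau_c$,
$$S_c-T_t=d\int_t^{\tau_c(x)}p_s\,ds=d\big(d^c\psi^c_t+b_{t,\tau_c(x)}\big),\qquad \psi_t^c=\int_t^{\tau_1}\min\big(\nu_s,ce^{-\Lambda e^s}\big)ds.$$
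The two functions in the minimum cross at $s=\tau_c(x)$, so differentiating $\psi^c_t$ produces no boundary term. By Proposition 3.3, $|b_{t,\tau_c(x)}|\lesssim c$.

Put $A_1=C_1+1$ and $S=(1-A_1c)S_c+A_1c\,\Omega$. By (3.8) and (4.2), Lemma 4.1 applies with $A$ independent of $c$ and
$$\psi_t=(1-A_1c)\psi^c_t+A_1c\,\varphi_t.$$
By (4.1), the limit satisfies
$$\tfrac14c\,(\tau_1-\tau_c)\le\psi\le Cc\,(1+\log\mathcal M).$$
Take $\lambda$ to be a sufficiently small fixed multiple of $1/c$. Then $\int e^{\lambda\psi}\sigma\lesssim1$, and so $\int(r_1/r_c)^{2\delta}d\mu\lesssim1$ for some $\delta>0$ independent of $c$.

Since $r_c^{-2}\mu(B(x,r_c))\lesssim c\lesssim r_1^2$, we conclude that
$$\int\Big(\frac{\mu(B(x,r_c(x)))}{r_c(x)^4}\Big)^\delta d\mu(x)\lesssim1.$$
Let $c\to0$ and apply Fatou's lemma. The ratio tends to infinity almost everywhere for the singular part of $\mu$, so that part vanishes. Thus $T$ is an $L^1$ form $\omega$, and $\mu=u\,dV$ with $\int u^{1+\delta}dV\lesssim1$.

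### Step 4: consequences

Hölder's inequality and (4.1) give $I(\tau)\lesssim r^\delta$. Then (4.5) and (3.5) give $\sup\nu_\tau\lesssim r^\delta$, after decreasing $\delta$. This proves B(1).

By (3.3), $T_\tau=\langle\omega\rangle+O(\nu_\tau/r)$, so $T_\tau\to\omega$ in $L^1$. In (4.2), both $\varphi_t$ and $b_{t,\tau_0}$ converge uniformly at rate $e^{\delta t}$, and their $C^1$ norms are $O(e^{-Ct})$. Their limits therefore satisfy a Hölder bound. This proves B(2).

Let $P=T_\tau^{1,1}+C\nu_\tau F$, as in Proposition 3.4. By (4.4), outside a set of volume $O(r^{\delta/2})$ we have
$$P\wedge\omega\le(1+r^{\delta/2})\sigma,\qquad P^2\ge(1-Cr^2)\sigma,\qquad \omega^2\ge\sigma.$$
Letting $r\to0$ and using (2.1) gives $\omega^2=\sigma$ almost everywhere. So $\omega$ is a weak solution.

The same inequalities show that, off the exceptional set, the eigenvalues of $P$ relative to $\omega$ are $1+O(r^{\delta/4})$. On that set, use $|P|+|\omega|\lesssim\mathcal M$ and the $L^{1+\delta}$ maximal inequality. After decreasing $\delta$, we obtain
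$$\|P-\omega\|_{L^1}\lesssim r^\delta,\qquad \|P\|_{C^1}\lesssim r^{-C}. \tag{4.6}$$

## 5. Partial regularity

Work in a fixed finite atlas, with coordinate balls whose centres range over compact sets covering $M$. Put
$$D(x,r)=\min_{S\text{ constant}}\ \operatorname{avg}_{B(x,r)}|\omega-S|.$$
Applying (4.6) at a scale that is a small power of $r$ gives some $\gamma\in(0,\frac12]$ with
$$\int D(x,r)\,dx\lesssim r^{2\gamma}. \tag{5.1}$$

**Lemma 5.1.** *There is $\kappa>0$ such that the following holds for small $r$. Put $\epsilon=r^\gamma$ and $r'=r\epsilon^{1/20}$. Suppose that $D(x,r)\le\epsilon$, and that $\mu(B(x,\rho))\le H\rho^4$ for all $\rho\ge r$, where $1\le H\le r^{-\kappa}$. Then $D(x,r')\le(r')^\gamma$.*

*Proof.* Write $B_\rho=B(x,\rho)$. We take $\kappa\le\frac12$, so that $Hr\le\epsilon$. Also $r\le\epsilon^2$.

*A constant comparison form.* For $y\in B_r$, a linear map $\mathrm{Id}+O(r)$ carries $(J(y),\sigma(y))$ to $(J(x),\sigma(x))$. It carries $\omega(y)$ to a $J(x)$-positive form $\omega'(y)$ with square $\sigma(x)$, and $|\omega'-\omega|\lesssim ru$.

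Let $S=\omega'(y_0)$, where $\omega(y_0)$ is within $\epsilon$ of a minimizing constant form. Put $\eta=\omega-S$. Then $|S|\lesssim H$ and $\operatorname{avg}_{B_r}|\eta|\lesssim\epsilon$. By (2.1) and the equation,
$$\eta\wedge S\ge-CHru\,dV,\qquad \eta^2=-2\eta\wedge S+O(r)\,dV. \tag{5.2}$$

*The self-dual part of $\eta$ is small.* Put $s=e^\tau=r\epsilon^{1/6}$. Every ball of radius $\rho\ge s$ centred in $B_{r/2}$ has mass $O(H\rho^4)$. Hence, on $B_{r/2}$,
$$\nu_\tau\lesssim Hs^2,\qquad |T_\tau-S|\lesssim(r/s)^4\epsilon+H(s/r)^{100}+Hs\lesssim H\epsilon^{1/3}.$$
For $t<\tau$, write $T_\tau-T_t=d(d^cv+b)$ as in (3.7). Since $\nu_t\lesssim\min(Hs^2,e^{\delta t})$, on $B_{r/2}$ we have
$$|v|\lesssim Hs^2|\log r|,\qquad |b|\lesssim Hs^2.$$

Let $\chi$ be a standard cutoff supported in $B_{r/2}$ and equal to one on $B_{r/4}$. Since $\eta$ is closed,
$$\int\chi\,(T_t-S)\wedge\eta=\int\chi\,(T_\tau-S)\wedge\eta+\int d\chi\wedge(d^cv+b)\wedge\eta.$$
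By (4.4), the left side tends to $\int\chi\eta^2$ as $t\to-\infty$.

Let $S^{a}$ be the $J$-anti-invariant part of $S$. Then $|S^a|\lesssim Hr$, $|\nabla S^a|\lesssim H$, and
$$d\chi\wedge d^cv\wedge\eta=dv\wedge d^c\chi\wedge(\eta+2S^a).$$
Integrate this term by parts to remove the derivative from $v$. The preceding bounds give
$$r^{-4}\Big|\int\chi\eta^2\Big|\lesssim H^2\epsilon^{4/3}|\log r|.$$

For the constant metric $S(\cdot,J(x)\cdot)$, the self-dual part $\eta^+$ is $(\eta\wedge S/S^2)S$ plus a $J(x)$-anti-invariant term of size $O(ru)$. So (5.2) gives
$$\operatorname{avg}_{B_{r/4}}|\eta^+|\lesssim H^C\epsilon^{4/3}|\log r|.$$
By B(1), the averaged $L^{1+\delta}$ norm of $\eta^+$ is $O(H^Cr^{-4})$. Interpolating, for a fixed $p>1$ sufficiently close to one,
$$\big(\operatorname{avg}_{B_{r/4}}|\eta^+|^p\big)^{1/p}\lesssim H^C\epsilon^{5/4}.$$

*Harmonic approximation.* In the same constant metric, $d\eta=0$ implies $\Delta\eta=2dd^*\eta^+$. Put
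$$\eta_1=2dd^*\Delta^{-1}(\mathbf 1_{B_{r/4}}\eta^+).$$
The Calderón–Zygmund inequality gives $\operatorname{avg}_{B_{r/4}}|\eta_1|\lesssim H^C\epsilon^{5/4}$. The form $\eta-\eta_1$ is harmonic on $B_{r/4}$, so its gradient on $B_{r/8}$ is $O(H^C\epsilon/r)$. The constants are polynomial in $H$, as a linear change of coordinates shows. Thus
$$D(x,r')\lesssim H^C\Big(\frac{r'}r\,\epsilon+\Big(\frac r{r'}\Big)^4\epsilon^{5/4}\Big)\lesssim H^C\epsilon^{21/20}.$$
Since $(r')^\gamma\ge\epsilon^{41/40}$, the lemma follows for $\kappa$ and $r$ small. ∎

**Proof of B(3).** Call $x$ *good* if $D(x,2r)\le r^\gamma/16$ and $\mathcal M(x)\le r^{-\kappa/2}$. By (5.1) and the maximal inequality, the points that are not good have volume $O(r^\delta)$.

Let $x$ be good, let $r$ be small, and let $y\in B(x,r)$. Apply Lemma 5.1 at $y$ repeatedly, with $r_0=r$ and $r_{j+1}=r_j^{1+\gamma/20}$.

To justify the iteration, suppose $D(y,r_j)\le r_j^\gamma$ and $r_{j+1}\le\rho\le r_j$. Then $D(y,\rho)$ is $O(r_j^{4\gamma/5})$. So is the difference between the means of $\omega$ on $B(y,\rho)$ and $B(y,r_j)$. These errors are summable, so the mass hypothesis persists with $H=Cr^{-\kappa/2}\le r^{-\kappa}$.

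It follows that $D(y,\rho)\lesssim\rho^{\gamma/2}$ for all $\rho\le r$. By Campanato's criterion, $\omega$ is Hölder continuous on $B(x,r)$, with interior bounds depending only on $r$ and the data.

Locally write $\omega=d\beta$ with $d^*\beta=0$. Then $\beta\in C^{1,\gamma/2}$ solves
$$(d\beta)^a=0,\qquad (d\beta)^2=\sigma,\qquad d^*\beta=0.$$
This system is elliptic, since its linearization is equivalent to $(d^+_{g_\omega},d^*)$. Difference quotients and Schauder estimates give smoothness on $B(x,r)$ and all derivative bounds on $B(x,r/2)$.

The union of the balls $B(x,r/2)$ over good points is the required open set. No good point lies within distance $r$ of the singular set, which gives the dimension bound. ∎

## 6. Existence and uniqueness

**Proof of Theorem A.** Let $\mathcal H\subset H^2(M;\mathbb R)$ be spanned by $[\Omega]$ and the closed anti-invariant forms orthogonal to it. Anti-invariant forms are self-dual, so by hypothesis $\mathcal H$ is a maximal positive subspace.

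Normalize the norm on two-forms so that $|F|=1$. A closed $L^2$ form $\alpha$ with class in $\mathcal H$ satisfies
$$\|\alpha^+\|_2^2-\|\alpha^-\|_2^2=[\alpha]^2\ge0.$$
By this inequality and Hodge theory, $\alpha\mapsto\alpha^+$ is an isomorphism from the space of such forms onto $L^2(\Lambda^+)$. Hence each $v\in L^2$ determines an anti-self-dual form $\mathcal Bv$ such that $vF+\mathcal Bv$ is closed with class in $\mathcal H$. The map $\mathcal B$ is linear, and $\|\mathcal Bv\|_2\le\|v\|_2$.

For $0<k<1$, the map
$$v\mapsto\big(f^2+k^2|\mathcal Bv|^2\big)^{1/2}$$
is a contraction of $L^2$. Let $v_k$ be its fixed point, and put
$$\alpha_k=v_kF+\mathcal Bv_k,\qquad P_k=v_kF+k\mathcal Bv_k.$$
Anti-self-dual forms are $J$-invariant. Thus $P_k$ is positive and $P_k^2=\sigma$. The closed form $\alpha_k$ satisfies
$$0\le[\alpha_k]^2=\int\sigma-(1-k^2)\|\mathcal Bv_k\|_2^2.$$
So the classes $[\alpha_k]$ are bounded, and $\|P_k-\alpha_k\|_2\to0$ as $k\to1$. The masses $\int P_k\wedge F=[\alpha_k]\cdot[\Omega]$ are also bounded.

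A subsequence of the $P_k$ therefore converges to a closed positive current $T$ with
$$T_{ac}^2\ge\sigma,\qquad [T]\in\mathcal H,\qquad [T]^2\le\int\sigma.$$
Since $T$ is nonzero and annihilates anti-invariant forms, $[T]=t[\Omega]$ for some $t>0$. Apply Sections 4 and 5 with $t\Omega$ in place of $\Omega$. They show that $t=1$ and that $T$ is a weak solution with the stated regularity.

If $\omega_1,\omega_2$ are weak solutions, their average satisfies the hypotheses of Theorem B, so its square is $\sigma$. Equality in (2.1) then gives $\omega_1=\omega_2$. ∎

## 7. Smooth solutions

Let $\omega$ be a smooth solution, and put $|\alpha|_\omega^2=\alpha\wedge J\alpha\wedge\omega/\sigma$. Then $u^{-1}|\alpha|^2\lesssim|\alpha|^2_\omega\lesssim u|\alpha|^2$. In this case the construction in (4.2) gives $\varphi\in C^2$ and $a\in C^1$.

For functions $w,\chi$, a one-form $a'$ and $\lambda>0$, integration by parts and Cauchy–Schwarz give
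$$\int\chi^2e^{\lambda w}\,d(d^cw+a')\wedge\omega\le\int e^{\lambda w}\Big(\lambda\chi^2|a'|_\omega^2+\frac4\lambda|d\chi|_\omega^2\Big)\sigma. \tag{7.1}$$

**Proof of B(4).** We have $d(d^c\varphi+a)\wedge\omega=\mu-\sigma$, with $\varphi$ and $a$ bounded. Taking $\lambda$ small in (7.1) gives
$$\int\chi^2u\,\sigma\lesssim\int(\chi^2+|d\chi|_\omega^2)\,\sigma.$$
Also $|d(\chi^2)|\lesssim\chi^2u+|d\chi|^2_\omega$. The embedding $W^{1,1}(g)\subset L^{4/3}$, applied to $\chi^2$, now gives the Sobolev inequality.

Testing it with distance cutoffs and iterating over dyadic radii shows, as usual, that $g_\omega$-balls of radius one have volume bounded below. The total volume is fixed, so the diameter is bounded. ∎

We use two results of [TWY]. First, [TWY, §3] proves
$$dd^c\log u\wedge\omega\ge-A_0\mu-C\sigma, \tag{7.2}$$
where $A_0$ depends only on the curvature and torsion of $\nabla$. Only $C$ depends on $\sigma$. Second, an upper bound for $u$ implies all the $C^\infty$ bounds [TWY, §§4–5].

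**Lemma 7.1.** *There is $\epsilon_0>0$, locally uniform in $(J,\Omega)$ and independent of $\sigma$, with the following property. Let $\chi$ be a smooth cutoff, possibly identically one. Suppose that $u\le C_0$ where $\chi\ne1$, and that near $\operatorname{supp}\chi$,*
$$\Omega-\omega=d(d^c\phi+a'),\qquad |\phi|\le C_0,\qquad |a'|\le\epsilon_0.$$
*Then $\omega$ has $C^\infty$ bounds depending only on the data, $\chi$ and $C_0$.*

*Proof.* Put $A=A_0+1$ and $w=\log u+A\phi$. By (7.2),
$$d(d^cw+Aa')\wedge\omega\ge\mu-C\sigma.$$
Choose $\epsilon_0$ so that $4A^2\,a'\wedge Ja'\wedge\omega\le\mu/2$. This choice does not involve $\sigma$. Then (7.1) with $\lambda=4$ gives $\int u^5\lesssim1+\int u^4$, so $\|u\|_5\lesssim1$.

Next, multiplying (7.2) by $u^q$ gives $q\int u^q|d\log u|_\omega^2\lesssim\int u^{q+1}$. By Cauchy–Schwarz, $\int|d(u^q)|\lesssim q\int u^{q+1}$ for $q\ge1$. Since $u$ is bounded below, the Sobolev inequality for $g$ gives
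$$\|u\|_{4q/3}\le(Cq)^{1/q}\|u\|_{q+1}^{1+1/q}.$$
Iterate with $q_j=3+(4/3)^j$, for which $q_0+1=5$ and $4q_j/3=q_{j+1}+1$. This bounds $\sup u$. ∎

**Proof of Theorem C(a).** The constants in Proposition 3.3 and the number $\epsilon_0$ are uniform near $(J_0,\omega_0)$. Fix $\tau$ very negative, and take the neighbourhood so small that $\|N\|_\infty$ is small. Then $|b_{t,\tau}|\le\epsilon_0/4$ for all $t<\tau$ and all closed positive currents in $[\Omega]$.

*Claim.* On a smaller neighbourhood there is a constant $C_0$ such that every closed $J$-compatible $\omega\in[\Omega]$ satisfies
$$\Omega-\omega_\tau=d(d^c\psi+a'),\qquad |\psi|\le C_0,\qquad |a'|\le\epsilon_0/2.$$
Here $\omega_\tau$ is the regularization from Section 3.

If not, there are counterexamples $\omega_i$ with $C_0=i$ and $(J_i,\Omega_i)\to(J_0,\omega_0)$. A subsequence converges weakly to a closed $J_0$-positive current $T\in[\omega_0]$, and $(\omega_i)_\tau\to T_\tau$ in $C^1$.

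A closed positive current in a Kähler class is a weak limit of Kähler forms in that class [BK]. So we can choose a Kähler form $\omega'\in[\omega_0]$ with $\omega'_\tau$ arbitrarily $C^1$-close to $T_\tau$. The Kähler $dd^c$-lemma and (3.7) give
$$\omega_0-\omega'_\tau=d(d^c_{J_0}\psi+a''),\qquad |a''|\le\epsilon_0/4.$$
For large $i$, the form $\Omega_i-(\omega_i)_\tau$ differs from the left side by a $C^1$-small exact form, which has a small primitive. Also $(J_i-J_0)d\psi\to0$. This gives the claimed decomposition for large $i$, a contradiction.

Adding (3.7) with $t\to-\infty$, we can apply Lemma 7.1 with $\chi=1$ and $\phi=\psi+\int_{-\infty}^\tau\nu_s\,ds$. This function is bounded by Step 4 of Section 4. So the $C^\infty$ estimates hold for every $\sigma$ on a fixed neighbourhood $\mathcal U_1$.

For existence, put $\mathcal H_\Omega=\mathbb R[\Omega]\oplus\operatorname{Re}H^{2,0}(M,J_0)$. This is a maximal positive subspace. Consider closed $J$-compatible forms $\omega$ with $[\omega]\in\mathcal H_\Omega$ and $[\omega]^2=[\Omega]^2$. Their classes converge uniformly to $[\omega_0]$ as $(J,\Omega)\to(J_0,\omega_0)$. Indeed, any weak limit is a closed positive $(1,1)$-current whose class lies in $\mathcal H_{\omega_0}$ and has square $[\omega_0]^2$.

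Hence, on a smaller path-connected neighbourhood $\mathcal U$, each such class contains a form $\Omega'$ with $(J,\Omega')\in\mathcal U_1$. We obtain $\Omega'$ by adding a small harmonic form to $\Omega$. The estimates therefore apply to all these classes.

Join $(J_0,\omega_0,\omega_0^2)$ to $(J,\Omega,\sigma)$ by a path of normalized data over $\mathcal U$, and seek solutions with class in $\mathcal H_{\Omega_t}$. Solvability is closed by the estimates. It is open by the implicit function theorem, as in [Do, We]: the linearization is equivalent to $\alpha\mapsto\alpha^+$ for $g_\omega$, which is an isomorphism on closed forms with class in $\mathcal H_{\Omega_t}$. ∎

**Proof of Theorem C(b).** It suffices to show that every subsequence has a further subsequence bounded in $C^\infty$. Write $\Omega_i-\omega_i=d(d^c_{J_i}\varphi_i+a_i)$ as in B(2). By Arzelà–Ascoli, we may assume $|a_i-\tilde a|\le\epsilon_0/2$ for a fixed smooth form $\tilde a$.

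On the curves of $\Sigma$, Hodge theory gives $\tilde a|_\Sigma=d^c\psi+\beta$ with $\beta$ closed. Pull $\psi$ and $\beta$ back to a tubular neighbourhood, and take both to be zero near the isolated points.

Since $T\Sigma$ is $J$-invariant, $\tilde a-d^c\psi-\beta$ annihilates it. So along $\Sigma$ this form equals $dk$ for some smooth function $k$ vanishing on $\Sigma$. On a smaller neighbourhood, for large $i$,
$$|a_i-d^c_{J_i}\psi-\beta-dk|\le\epsilon_0.$$
Apply Lemma 7.1 with $\phi=\varphi_i+\psi$ and a cutoff supported in this neighbourhood and equal to one near $\Sigma$. ∎
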